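\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\vol}{\operatorname{vol}}
\parskip=\medskipamount

\begin{document}
\title[Interval exchanges with many ergodic measures]
{Hausdorff dimension of interval exchanges with many ergodic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be an irreducible permutation of genus $g\geq 2$ and let
$2\leq k\leq g$. We show that the minimal interval exchanges with
permutation $\pi$ and exactly $k$ ergodic measures form a set of
Hausdorff codimension $(k-1)/2$ in the hyperelliptic case, $1$ in the
non-hyperelliptic case with even spin and $k=g$, and $1/2$ in all other
cases. This answers a question of Chaika and Masur.
\end{abstract}

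\maketitle

\section{Introduction}

Let $\pi$ be an irreducible permutation on $d$ letters and let
$\Delta\subset\R^d$ be the open simplex of positive vectors with sum one.
A point $\lambda\in\Delta$ determines an \emph{interval exchange}
$T_\lambda$, which cuts the unit interval into pieces of lengths
$\lambda_\alpha$ and reorders them according to $\pi$. It is a return map
for the vertical flow on a \emph{translation surface}. The genus $g$ of
this surface only depends on $\pi$, and so does the component $\cC$ of the
stratum of abelian differentials which contains it once marked points are
forgotten. The components of a stratum are distinguished by
\emph{hyperellipticity} and, if all zeros have even order, by the parity
of a \emph{spin structure} \cite{KZ03}.

Denote by $E_k(\pi)\subset\Delta$ the set of all $\lambda$ such that
$T_\lambda$ is minimal and has exactly $k$ ergodic probability measures.
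This set has full measure for $k=1$ \cite{M82,V82} and is empty for $k>g$
\cite{Ka73,V78}. Fickenscher \cite{F14} showed that $E_g(\pi)$ is never
empty (see \cite{BCH25} for non-orientable laminations). For $g\geq 2$ the
union of the sets $E_k(\pi)$, $k\geq 2$, has Hausdorff codimension less
than one \cite{MS91} and at least $1/2$ \cite{M92}. Athreya and Chaika
\cite{AC15} for $d=4$, and Chaika and Masur \cite{CM20} for $d\geq5$,
proved that the codimension equals $1/2$ in the hyperelliptic Rauzy class.
Recently Wei \cite{W26} obtained the corresponding sharp result for
nonergodic directions in one non-hyperelliptic component of each stratum
$\mathcal{H}(g-1,g-1)$, using splittings into $g$ tori.

The examples of Chaika and Masur have two ergodic measures, and they ask
for the Hausdorff dimension of the set of interval exchanges with $k$
ergodic measures for every $k$ \cite[Section 1]{CM20}. We answer this
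question for all permutations. For $2\leq k\leq g$ put
\[
j(\cC,k)=\begin{cases}
k-1&\text{if $\cC$ is hyperelliptic,}\\
2&\text{if $\cC$ is not hyperelliptic, has even spin, and $k=g$,}\\
1&\text{otherwise.}
\end{cases}
\]

\bigskip

{\bf Theorem:} {\it For every irreducible permutation $\pi$ on $d$ letters
and $2\leq k\leq g$,
\[\dim_H E_k(\pi)=d-1-\tfrac12\, j(\cC,k).\]
The surfaces in $\cC$ whose vertical flow is minimal with exactly $k$
ergodic measures also form a set of Hausdorff codimension $j(\cC,k)/2$.}

\bigskip

For example, for permutations on eight letters in the hyperelliptic, even
and odd component of $\mathcal{H}(6)$, the dimension of $E_4(\pi)$ equals
$11/2$, $6$ and $13/2$, respectively.

The lower bound develops the idea with which Hamenst\"adt \cite{H05}
produced closed Teichm\"uller geodesics in the thin part of moduli space.
She splits a train track for a long time inside a subsurface, so that the
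remaining branches have very small weight, and then passes to an
overlapping subsurface before the short curve becomes long. We work in $k$
disjoint subsurfaces at once, joined by branches with only $j$ independent
weights, and we allow essentially all splitting sequences in them. Each
subsurface accounts for one ergodic measure, and each small weight costs
half a dimension. The upper bound comes from the count of closed geodesics
in the thin part by Eskin, Mirzakhani and Rafi \cite{EMR19}.

Section 2 collects the tools we need. Section 3 introduces the
combinatorial models, and Section 4 uses them to establish the lower
bound. Section 5 contains the upper bound and completes the proof.

\section{Interval exchanges and translation surfaces}

This section fixes notation and derives some consequences of results from
\cite{AGY06,KZ03,V82}. We write $|x|$ for the $\ell^1$-norm of a vector and
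$\Vert B\Vert$ for the largest norm of a column of a matrix. Nonnegative
matrices act projectively on $\Delta$. If $B$ is unimodular, then
$\vol(\Delta)/\vol(B\Delta)$ is the product of the norms of the columns
of $B$. The letter $C$ denotes constants which may change from line to
line.

A translation surface $X$ comes with a finite set $\Sigma$ of zeros and
possibly marked points. Its vertical flow is \emph{minimal} if every
infinite half-leaf is dense. This holds if there is no vertical saddle
connection \cite{Ke75}. By an invariant measure we mean a transverse
invariant measure without atoms; it defines a class in
$H^1(X,\Sigma;\R)$. For a minimal flow, the classes of the ergodic
measures are linearly independent even in $H^1(X;\R)$ \cite{Ka73}.

We write a permutation as a top and a bottom row of letters. In a
\emph{Rauzy move} the last letter $\alpha$ of one row \emph{beats} the last
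letter $\beta$ of the other row, and $\beta$ is moved in its row to the
place right after $\alpha$. The matrix $B$ of the move sends $e_\beta$ to
$e_\beta+e_\alpha$ and fixes the other basis vectors. For $x>0$, the
exchange with the new rows and lengths $x$ is the first return map of the
exchange with the old rows and lengths $Bx$ to an interval shortened at
its right end. If $\alpha$ keeps winning, the rows are restored once it has
beaten every letter which follows it in the other row. We call this loop
the \emph{cycle of $\alpha$}. The matrix $B_\gamma$ of a path $\gamma$ is
the product of the matrices of its moves, from left to right. Matrices of
loops preserve the alternating form $\Omega_\pi$, where
$\Omega_\pi(e_\alpha,e_\beta)=1$ if $\alpha$ precedes $\beta$ on top and
follows it on the bottom, and $\Omega_\pi(e_\alpha,e_\beta)=0$ if their
order is the same in both rows.

Let $\Theta$ be the open cone of all $\tau\in\R^d$ whose proper initial sums
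are positive along the top row and negative along the bottom row. For
$\lambda>0$ and $\tau\in\Theta$, Veech's construction gives a surface
$X(\lambda,\tau)$ with period coordinates $\lambda+i\tau$ which suspends
$T_\lambda$. The \emph{Teichm\"uller flow} acts by
$\Phi^tX(\lambda,\tau)=X(e^t\lambda,e^{-t}\tau)$. If $B$ is the matrix of a
loop, then $B^{-1}\Theta\subset\Theta$, and
$X(\lambda,\tau)=X(B^{-1}\lambda,B^{-1}\tau)$ whenever $B^{-1}\lambda>0$.

\begin{lemma}\label{inverse}
The matrix $B$ of any loop at $\pi$ satisfies
$\Vert B^{-1}\Vert\leq C\Vert B\Vert$.
\end{lemma}
\begin{proof}
For $\tau\in\Theta$ let $h_\alpha(\tau)$ be the sum of $\tau$ over the
letters before $\alpha$ on top, minus the corresponding sum on the bottom.
These are the heights of Veech's rectangles, and
$h(B^{-1}\tau)=B^Th(\tau)$. Every proper initial sum is at most
$\max h_\alpha(\tau)$ in absolute value, and no letter is last in both
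rows. Hence $|\tau|\leq C|h(\tau)|$ on $\Theta$, and
$|B^{-1}\tau|\leq C\Vert B\Vert\,|\tau|$. The cone $\Theta$ contains a
basis.
\end{proof}

We use the following results of \cite[Section 4]{AGY06}. There is a loop
$\gamma_*$ at $\pi$ with positive matrix $B_*$ such that the closure of
$\Theta_*=B_*^{-1}\Theta$ lies in $\Theta\cup\{0\}$. Put
$\Delta_*=B_*\Delta$. There is a countable family of loops $\gamma$, each
beginning and ending with $\gamma_*$, such that the simplices
$B_\gamma\Delta_*$ are disjoint and fill $\Delta_*$ up to measure zero. The
map which equals $B_\gamma^{-1}$ on $B_\gamma\Delta_*$ preserves a
probability measure with density bounded above and below, and the function
$\log\Vert B_\gamma\Vert$ has a finite exponential moment.

Thus almost every $\lambda\in\Delta_*$ has an itinerary
$\gamma_1,\gamma_2,\dots$. For $t\geq2$ define its \emph{$t$-prefix} as the
shortest path $\gamma=\gamma_1\cdots\gamma_\nu$ with
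$\Vert B_\gamma\Vert\geq e^t$. Since $\Vert B_\gamma\Vert\geq 2^\nu$, we have
$\nu\leq 2t$. Since $\gamma$ ends with $\gamma_*$, the columns of $B_\gamma$
have comparable norms, and
$\vol(B_\gamma\Delta_*)\leq C\Vert B_\gamma\Vert^{-d}$. By invariance of
the measure there is $\sigma>0$ with
\begin{equation}\label{tail}
\vol\{\lambda\in\Delta_*\mid \log\Vert B_{\gamma_i}\Vert>s
\text{ for some }i\leq 2t\}\leq Cte^{-\sigma s}.
\end{equation}

\begin{lemma}\label{paths}
Let $\pi$ be irreducible on $d\geq2$ letters. There is $\kappa\in(0,1)$ such
that for all large $T$ there are at least $e^{dT}/C$ loops at $\pi$, none an
initial part of another, with the following properties. Each loop has at
most $T^C$ moves, the columns of its matrix $B$ have norms in
$[e^T/C,T^Ce^T]$, and $B\Delta$ has diameter at most $Ce^{-\kappa T}$.
\end{lemma}
\begin{proof}
Consider the $T$-prefixes. We have
$T\leq\sum_{i\leq\nu}\log\Vert B_{\gamma_i}\Vert$. By Markov's inequality
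and (\ref{tail}), for large $C$ at least half of $\Delta_*$ has a prefix
with $\nu\geq T/C$ and $\Vert B_{\gamma_i}\Vert\leq T^C$ for all $i\leq\nu$.
Comparing volumes, there are at least $e^{dT}/C$ such prefixes. The loop
$\gamma_i$ has at most $d\Vert B_{\gamma_i}\Vert$ moves. Each $B_{\gamma_i}$
has $B_*$ as a factor and therefore contracts the Hilbert metric by a
uniform factor. This gives the bound on the diameter.
\end{proof}

Following \cite{AGY06}, for a relative cohomology class $v$ put
$\Vert v\Vert_X=\sup|v(s)|/{\rm length}(s)$, where $s$ ranges over the
saddle connections of $X$ or, equivalently, over all paths with endpoints
in $\Sigma$. This norm depends continuously on $X$. If $X$ has periods
$x+iy$, then
\begin{equation}\label{monotone}
\Vert e^tv\Vert_{\Phi^tX}=\sup_s\frac{|v(s)|}{(x(s)^2+e^{-4t}y(s)^2)^{1/2}}.
\end{equation}
This is nondecreasing in $t$, and at most $e^{2t}\Vert v\Vert_X$ for
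$t\geq0$. Likewise $\Vert e^{-t}v\Vert_{\Phi^tX}$ is nonincreasing. Call two
surfaces \emph{$K$-close} if there is a $K$-bilipschitz homeomorphism
between them which preserves $\Sigma$. Such a map changes the norm by a
factor of at most $K$. The next lemma is a variant of
\cite[Section 5]{AG13}.

\begin{lemma}\label{close}
If $v$ is real or purely imaginary and $\Vert v\Vert_X\leq1/2$, then the
straight path $X+uv$, $0\leq u\leq1$, is defined in period coordinates and
consists of surfaces which are $2$-close to $X$.
\end{lemma}
\begin{proof}
Up to rotation, $v$ is real. It is the coboundary of a $1/2$-Lipschitz
function $f$ on the preimage of $\Sigma$ in the universal cover. Extend $f$
by $f(z)=\inf_p(f(p)+{\rm dist}(z,p)/2)$. The extension is $1/2$-Lipschitz,
and deck transformations change it by constants. The charts $z+uf(z)$ are
$2$-bilipschitz. They define a translation structure with the same cone
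angles and with the required periods.
\end{proof}

Fix $k$ and call a surface \emph{good} if its vertical flow is minimal
with exactly $k$ ergodic measures. In a small period chart, surfaces with
the same real periods have the same vertical foliation: use the piecewise
affine map on a common triangulation. So goodness is locally a condition
on the real periods.

\begin{lemma}\label{homogeneous}
There is a number $\delta(\cC,k)$ such that the good real periods have
Hausdorff codimension $\delta(\cC,k)$ in every small period chart of $\cC$,
with or without marked points. In particular,
$\dim_HE_k(\pi)=d-1-\delta(\cC,k)$.
\end{lemma}
\begin{proof}
Let $X,X'\in\cC$ have area one, fix a neighborhood of $X'$ and let $\rho>0$
be small. By ergodicity \cite{M82,V82} there are $X_1$ arbitrarily near $X$
and $t>0$ with $\Phi^{-t}X_1$ arbitrarily near $X'$. By (\ref{monotone}), for
real $v$ with $\Vert v\Vert_{X_1}\leq\rho$ the surface
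$\Phi^{-t}(X_1+v)=\Phi^{-t}X_1+e^{-t}v$ lies in the given neighborhood. This
embeds a neighborhood of the real periods of $X$ affinely into the chart at
$X'$, preserving goodness. By symmetry, the local dimension of the good
set is the same at all points. Forgetting marked points is locally a linear
surjection on real periods, so it preserves the codimension. Finally,
goodness is invariant under scaling.
\end{proof}

If $G\subset X$ is a nonempty union of saddle connections with disjoint
interiors, then there is an exact sequence with real coefficients
\begin{equation}\label{exact}
0\to H_2(X)\to H_2(X,G\cup\Sigma)\to H_1(G\cup\Sigma,\Sigma)\to H_1(X,\Sigma).
\end{equation}
The two middle terms have the components of $X-G$ and the edges of $G$ as
bases. We call the rank of the last map the \emph{rank of $G$}.

Suppose that $G$ consists of $m$ homologous edges. Then $X-G$ has $m$
components. Their boundaries have zero holonomy, so each has one edge on its
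left and one on its right, and they are arranged in a cycle. If the edges
are closed, we call the completions of the components \emph{blocks}. A union
of consecutive blocks is again a block. A block has \emph{type $(m_-,m_+)$}
if it has two boundary circles, with angles $(2m_\pm+1)\pi$. It has
\emph{type $(m)$} if it has one boundary circle, whose two corners have
total angle $2m\pi$. A cylinder has type $(0,0)$. Joining the two edges of a
block $N$ by a cylinder gives a closed surface $\hat N$. The zeros of
$\hat N$ on the boundary of this cylinder have orders $m_-,m_+$ in the first
case, and there is a single one of order $m$ in the second.

If all zeros of $X$ are even, then $q(c)={\rm ind}(c)+1$, where ${\rm ind}$
is the turning number of a simple closed curve, defines a quadratic form on
$H_1(X;\mathbb{Z}/2)$. The spin parity $\phi(X)$ is its Arf invariant. The
following is a case of the surgery calculus of \cite{EMZ03}.

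\begin{lemma}\label{blocks}
Let $X$ be a cycle of blocks $N_i$, at least one of which is a cylinder.
\begin{enumerate}
\item Apart from the interior zeros of the blocks, $X$ has one zero of order
$m_++m_1+\dots+m_r+m'_-$ for each string of consecutive blocks of types
$(m_-,m_+),(m_1),\dots,(m_r),(m'_-,m'_+)$. Here $r\geq0$, and the first and
last block may coincide.
\item If all $\hat N_i$ have only even zeros, then
$\phi(X)+1=\sum_i(\phi(\hat N_i)+1)$ modulo $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The corners along such a string are identified to one point, and (1) follows
by adding angles. For (2) choose in $N_i$ an arc $\beta_i$ which meets the
two edges orthogonally at their midpoints, and a full set of handles
disjoint from $\beta_i$, with Arf invariant $A_i$. The core of the cylinder
has $q=1$. Thus $\phi(\hat N_i)=A_i+{\rm ind}(\beta_i)+1$ and
$\phi(X)=\sum A_i+\sum{\rm ind}(\beta_i)+1$.
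\end{proof}

\section{Combs}

Our models are oriented train tracks, which we describe as exchanges on
several intervals. Fix $j\geq1$ and letters $a_1,\dots,a_j$, called
\emph{connectors}. A \emph{comb} is a finite collection of rectangles. The
$i$-th rectangle has a letter $b_i$ of its own and two words $W_i,W_i'$,
which are orderings of the same set of letters. There are two kinds of
rectangles.
\begin{itemize}
\item In a \emph{plain} rectangle the words only contain connectors. At least
one plain rectangle contains only $a_1$, for each $2\leq l\leq j$ exactly one
contains just $a_{l-1}$ and $a_l$, and there are no others.
\item In a \emph{full} rectangle the words contain one connector and at least
one \emph{private} letter, which occurs in no other rectangle. Deleting the
connector leaves words $U_i,U_i'$.
\end{itemize}
A connector of odd index is always the last letter of both words, and a
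connector of even index is the first letter of both. For each connector, the
rectangles containing it are cyclically ordered. A \emph{$(j,k)$-comb} is a
comb with $j$ connectors and $k-j$ full rectangles.

Let $d$ be the number of letters and let $x\in\R^d$ be positive. Give the
$i$-th rectangle width $x_{b_i}$. Divide its right and left side, from top to
bottom, into edges of lengths $x_\alpha$ labeled by $W_i$ and $W_i'$,
respectively. Glue its top to its bottom, and glue edges with the same
private label. Glue each right edge labeled by a connector to the left edge
with this label of the next rectangle in the cyclic order. We obtain a
translation surface $X(x)$ in which each rectangle is a vertical cylinder.
The set $\Sigma$ consists of the endpoints of the edges.

The relations in $H_1(X(x),\Sigma)$ given by the rectangles say precisely
that all copies of each connector are homologous. Indeed, once this is
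known for $a_{l-1}$, all rectangles containing $a_l$, with at most one
exception, identify two consecutive copies of $a_l$. So the letters form a
basis of $H_1(X(x),\Sigma)$.

We consider the flow in direction $(1,1)$. After a linear change which makes
it vertical, the $x_\alpha$ are the real period coordinates up to sign. The
return map $T_x$ to the transverse diagonals $I_i$ of the rectangles has top
row $(b_i,W_i)$ and bottom row $(W_i',b_i)$ on $I_i$. The top interval of a
connector is mapped to its bottom interval in the next rectangle.

We use two kinds of \emph{operations}. Each has a nonnegative unimodular
matrix $A$ such that, for all $x>0$, the map $T_x$ is the first return map of
$T_{Ax}$ to a union of subintervals of the $I_i$, with visits counted by $A$.

The first kind is a Rauzy loop for the two rows of one rectangle in which no
connector wins. The second is the \emph{twist} along a connector $a$. Its
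matrix adds $w=\sum x_{b_i}$ to $x_a$, the sum being taken over the
rectangles containing $a$, and we say that $a$ beats these letters $b_i$. To
see the return map, suppose that $a$ has odd index and measure the distance
$u$ from the right ends of the $I_i$. The map $T_{Ax}$ sends the top interval
of $b_i$ onto $0<u<x_{b_i}$ in $I_i$. On the top interval $0<u<x_a+w$ of $a$
it moves points to the next rectangle and increases $u$ by the width of that
rectangle. Remove $0<u<w$ from all these intervals. The image of $b_i$ then
travels once through the cycle of rectangles and first returns as
$w<u<w+x_{b_i}$ in $I_i$. So the return map is $T_x$. For even index, remove
length $w$ at the left ends and apply this argument to the inverse map.

Let $\Omega$ be the sum over the rectangles of the alternating forms of
their pairs of rows. For a plain rectangle $i$ and a connector $a$ we have
\begin{equation}\label{omega}
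\Omega(e_{b_i},x)=\sum_{a\in W_i}x_a,\qquad
\Omega(e_a,x)=-\sum_{i:\,a\in W_i}x_{b_i}.
\end{equation}
All operations preserve $\Omega$. Namely, a Rauzy loop preserves the form of
its rectangle and changes no coordinate used by another rectangle, and a
twist is the transvection $x\mapsto x-\Omega(e_a,x)e_a$.

\begin{lemma}\label{limit}
Let $A_1,A_2,\dots$ be a sequence of operations in which the cycle of each
$b_i$ occurs infinitely often, and let $D=\bigcap_nA_1\cdots A_n\Delta$. For
$x\in D$ the flow on $X(x)$ is minimal and has exactly $\dim D+1$ ergodic
measures.
\end{lemma}
\begin{proof}
A saddle connection of the flow corresponds to a finite orbit segment from an
interior division point of a bottom row to one of a top row. After an
operation, those of its points which lie in the interiors of the shortened
intervals form such a segment for the return map. So the number of its
points stays positive and does not increase. The cycle of $b_i$ shortens
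$I_i$ to the top interval of $b_i$, and hence removes all top division points
from its interior. Thus the number of points cannot become constant.
Therefore there is no saddle connection, and the flow is minimal.

An invariant probability measure of $T_x$ has full support and restricts to
an invariant measure of each return map. So its class lies in $D$.
Conversely, let $x'\in D$. Along the segment $[x,x']\subset D$, the points of
the forward orbits of the bottom division points move continuously, are
dense, and never collide. Hence $T_x$ and $T_{x'}$ are conjugate by an order
preserving homeomorphism, and $x'$ is the class of an invariant measure of
$T_x$. Since the ergodic classes are linearly independent, $D$ is a simplex
with these classes as its vertices.
\end{proof}

The construction in the next lemma is related to the one-cylinder
representatives of \cite{Z08}.

\begin{lemma}\label{realize}
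For every component $\cC$ and $2\leq k\leq g$ there is a $(j,k)$-comb with
$j=j(\cC,k)$ whose surfaces lie in $\cC$.
\end{lemma}
\begin{proof}
Let $S_m$ be a rectangle with one connector and $m-1$ private letters such
that $U'$ is the reverse of $U$. Thus $S_1$ is plain.

\emph{Hyperelliptic components.} Let $d=\dim_{\mathbb C}\cC\in\{2g,2g+1\}$ and
$j=k-1$. Take $j$ plain rectangles and one rectangle $S_{d-2j}$ with connector
$a_j$. Each vertical cylinder has a half-turn which matches the labels on its
two sides. Every connector has two copies, so the half-turns fit together to
an involution. It acts by $-1$ on the basis of $H_1(X,\Sigma)$. Hence the
quotient is a sphere in which $\Sigma$ becomes one point, and $X\in\cC$.

Conversely, suppose that a comb surface without marked points lies in a
hyperelliptic component. The involution acts by $-1$ on $H_1(X,\Sigma)$ and on
$H_1(X-\Sigma)$. Cores of disjoint maximal cylinders are independent in
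$H_1(X-\Sigma)$, so it preserves every cylinder. It exchanges the two sides of
each rectangle and matches their labels. Therefore $a_1$ lies in at most two
rectangles, and $U_i'$ is the reverse of $U_i$ for all $i$. Each comb built
below in a stratum with a hyperelliptic component violates one of these two
conditions. By \cite{KZ03} it then suffices to check its zeros and its parity.

\emph{Large $k$.} The copies of $a_1$ cut a comb surface into blocks. By the
first step $\hat S_m$ is hyperelliptic. So $S_m$ has no interior zeros, and its
type is $(m)$ for even $m$ and $(\frac{m-1}2,\frac{m-1}2)$ for odd $m$.
Moreover $\phi(\hat S_1)=\phi(\hat S_2)=1$ and
$\phi(\hat S_4)=\phi(\hat S_5)=0$ \cite{KZ03}. A cyclic word in positive
integers which contains $1$ defines a comb with $j=1$, the entry $m$ standing
for $S_m$.

Group the odd zeros of $\cC$ in pairs. Concatenate a word $2^n\,1$ for each
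zero of order $2n$ and a word $2^n\,3\,2^{n'}\,1$ for each pair of orders
$2n+1,2n'+1$, where exponents denote repetition. By Lemma \ref{blocks} this is
a $(1,g)$-comb in the right stratum, with odd spin if all zeros are even.

If $\cC$ is even and not hyperelliptic, then $g\geq4$. Replace one subword
$2\,2\,1$ by $4\,1$ or, if all zeros are double, one subword $2\,1\,2\,1$ by
$5\,1$. This keeps the zeros and gives a $(1,g-1)$-comb of even spin. Now
replace the block $S_m$, $m\in\{4,5\}$, by the block $N$ formed by a plain
rectangle containing $a_1,a_2$ and a rectangle $S_{m-2}$ with connector $a_2$.
By the first step, $\hat N$ and $\hat S_m$ lie in the same hyperelliptic
component, so $N$ and $S_m$ have the same type and parity. We obtain a
$(2,g)$-comb of even spin.

\emph{Smaller $k$, all zeros even.} Write the cyclic word as $(2,u,1,u')$,
where $u$ is nonempty and contains the entry $4$ or $5$ if there is one. Let
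$N$ be the union of the blocks $(2,u)$. Replace it by a single full rectangle
$N'$ in which $U$ is a concatenation of subwords whose lengths are the entries
of $(u,1)$, and $U'$ is obtained by reversing each subword.

Cut $\hat N'$ along the horizontal saddle connections at the ends of the
subwords. They are closed and homologous. A subword of length $m$ gives a block
whose closure is one vertical cylinder with $m+1$ edges in reversed cyclic
order. This closure is hyperelliptic, so the block has the type and parity of
$S_m$. The strip of the connector, together with the added cylinder, is a slit
torus and has the type and parity of $S_2$. By Lemma \ref{blocks}, $\hat N'$ has
the zeros and the parity of the word $(2,u,1)$, that is, of $\hat N$. Both sides
of the added cylinder meet the zero belonging to the initial entry $2$. So $N'$
has type $(m)$, where $m$ is the order of this zero, and the other zeros of
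$\hat N$ are interior to $N'$. The block $N$ has type $(m)$ or $(m,m_+)$ and is
followed by a cylinder. Hence the replacement changes neither the zeros nor the
parity of the comb. Varying $u$ gives all remaining values of $k$.

\emph{Smaller $k$, some zero odd.} Let $N$ be a union of consecutive blocks
which omits a cylinder, begins and ends with a full rectangle, and contains
$g-k+1$ full rectangles. Its type is $(m)$ with $m\geq2$ or $(m_-,m_+)$ with
$m_\pm\geq1$. Take a surface $Y$ which has the interior zeros of $N$ and in
addition a point $p=q$ of order $m-2$, or two points $p,q$ of orders $m_\pm-1$.
Points of order zero are marked points. Every component contains one-cylinder
surfaces \cite{KZ03,Z08}, so we may assume that $Y$ is one vertical cylinder.
After a shear, a horizontal segment across this cylinder joins $p$ to $q$. Cut
along it and insert a strip for the connector. This adds a right angle at each
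of four corners, and it gives a full rectangle with the type and the interior
zeros of $N$. Substitute it for $N$. If $k=2$ and the stratum is
$\mathcal{H}(g-1,g-1)$, then $Y$ has genus $g-1\geq3$. We then choose $Y$ outside
the hyperelliptic component, so that $U'$ is not the reverse of $U$.
\end{proof}

\section{Many ergodic measures}

Fix a $(j,k)$-comb with $d$ letters. Divide the letters other than the
connectors into $k$ \emph{colors}. Color $1$ consists of the letters $b_i$ of the
plain rectangles containing only $a_1$. For $2\leq l\leq j$, color $l$ consists
of the letter $b_i$ of the plain rectangle containing $a_{l-1},a_l$. Each full
rectangle gives one further color, consisting of $b_i$ and its private letters.
For $l\leq j$ choose a letter $p_l$ of color $l$.

Let $M$ be the product of the matrices of the operations performed so far, and
let $v_\alpha=Me_\alpha$. When $\alpha$ beats $\beta$, the column $v_\alpha$ is
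added to $v_\beta$. A nonnegative vector is \emph{$\epsilon$-pure} of a given
color if the coordinates outside this color make up at most the fraction
$\epsilon$ of its norm. Sums of such vectors are $\epsilon$-pure. The matrix $M$
is $\epsilon$-pure if $v_\alpha$ is $\epsilon$-pure of the color of $\alpha$
whenever $\alpha$ is not a connector. As in Keane's example \cite{Ke77}, purity
will keep the ergodic measures apart.

Our Rauzy loops preserve purity, but minimality requires twists as well. The
following sequence of operations lets every connector win and loses little
purity. It plays the role of the change of subsurface in \cite{H05}.

Let $L$ be large and $H\geq\Vert M\Vert$. A \emph{relay at scale $H$} contains
$j+k$ \emph{boosts}. The $s$-th boost, by a letter $\alpha$, repeats the cycle of
$\alpha$, or the twist if $\alpha$ is a connector, exactly
$\lceil HL^{2s}/|v_\alpha|\rceil$ times. The relay has four steps.
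\begin{enumerate}
\item Boost by $p_j,p_{j-1},\dots,p_1$, in this order.
\item Boost by $a_1,a_2,\dots,a_j$, in this order.
\item In each full rectangle, let $b_i$ beat the connector if the connector is
last on top. Boost by the private letter which is now last on top. Then let
$b_i$ beat all private letters, which restores the rows.
\item In each rectangle perform the cycle of $b_i$. In each full rectangle also
perform a fixed loop in which the connector does not win and whose matrix is
positive on the color of the rectangle.
\end{enumerate}

The loops in step (4) come from the following \emph{lifting} procedure (compare
\cite[Section 5]{AGY06}). Deleting the connector from the rows of a full
rectangle leaves the irreducible permutation with rows $(b_i,U_i)$ and
$(U_i',b_i)$. Given a Rauzy path for it, perform the same moves with the
connector present, and let the connector lose whenever it is last in a row. By
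irreducibility this inserts at most one move before each given move. Every move
can be undone by completing the cycle of its winner. As there are finitely many
permutations, the lifted path can be closed to a loop by a bounded number of
moves in which the connector does not win. The new columns of the color are
bounded nonnegative integer combinations of those of the given path.

Put $s_0=2(j+k)+1$. By induction, all columns have norm at most $HL^{2s-1}$ just
before the $s$-th boost. So a boost by a letter with an $\epsilon$-pure column
makes the columns of all its losers $(\epsilon+1/L)$-pure of the same color. In
step (1), the last boost to affect $a_l$ is the one by $p_l$. In step (2), the
last boost to affect the letters of color $l\leq j$ is the one by $a_l$. Private
letters are not affected by these two steps, so step (3) returns $b_i$ to its own
color. Thus a relay turns an $\epsilon$-pure matrix into an
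$(\epsilon+2/L)$-pure matrix, and all its columns have norms in $[H,HL^{s_0}]$.

We now build a tree of matrices. Fix a large $n_0$. The root is the identity, of
level $n_0-1$, and $H_{n_0-1}=1$. Let $M$ have level $n-1$. A \emph{child} of $M$
is obtained as follows, with $L=n^2$.

First comes the \emph{free part}. In each full rectangle perform the lift of one
of the loops of Lemma \ref{paths} for $T=n^2$. In each plain rectangle perform the
cycle of $b_i$ any number of times between $1$ and $e^{n^2}$. A lifted loop has at
most $n^C$ moves, so its connector column has norm at most $n^Ce^{n^2}$, like the
others. Hence for a suitable constant $C_0$, all columns now have norm at most
$H=n^{C_0}e^{n^2}H_{n-1}$.

Then perform $d+1$ relays, at the scales $H,HL^{s_0},\dots,HL^{ds_0}$, and put
$H_n=HL^{(d+1)s_0}$. For a matrix $M$ of level $n$, denote by $M^+$ the partial
product at the end of the first of these $d+1$ relays.

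All matrices $M,M^+$ are $\epsilon_0$-pure, where
$\epsilon_0=2(d+1)\sum_{n\geq n_0}n^{-2}$ is as small as we wish. At level $n$ their
columns have norms in $[n^{-C}H_n,H_n]$. Put $t_n=\sum_{m=n_0}^nm^2$. In statements
about level $n$, the symbols $\lesssim,\gtrsim$ denote inequalities up to a factor
$e^{Cn\log n}$. Thus $e^{t_n}\leq H_n\lesssim e^{t_n}$. All matrices of one level
have the same number of children. Since $d-j$ letters are colored, there are
$\gtrsim e^{(d-j)t_n}$ matrices of level $n$.

\begin{lemma}\label{tree}
The matrices $M$ of level $n$ have the following properties.
\begin{enumerate}
\item The simplices $M^+\Delta$ are pairwise disjoint.
\item $\Vert(M^+)^{-1}\Vert\lesssim e^{t_n}$.
\item $M^+\Delta$ lies within distance $\lesssim e^{-\kappa t_n}$ of an affine
subspace of dimension $k-1$.
\item The points of $\overline{M\Delta}$ have barycentric coordinates at least
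$2\theta_n$ in $M^+\Delta$, where $\theta_n=n^{-C}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M_0$ be the parent of $M$. Write $M^+=M_0FG_1$ and $M=M^+G_2$, where $F$ is the
matrix of the free part together with step (1) of the first relay. In each later
boost, the column of the winner has norm at least $n^{-C}H_n$. For the private
letters this follows from Lemma \ref{paths}. Hence $G_1,G_2$ and, by
unimodularity, their inverses have norm at most $n^C$.

The matrix $F$ is a product of matrices $F_i$ of Rauzy loops, one for each
rectangle. None of them changes a connector coordinate. Therefore
$F^{\pm1}-I=\sum_i(F_i^{\pm1}-I)$, and Lemma \ref{inverse} gives
$\Vert F^{\pm1}\Vert\leq n^Ce^{n^2}$. Multiplying over the levels proves (2).

For (1) it suffices to treat children of $M_0$. Let $z=Fy$, where $y=G_1y'$ and
$y'>0$. We show that $z$ determines the free choices. For a full rectangle, the
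chosen loop is an initial part of the Rauzy path of the restriction of $z$ to its
letters, so it is determined. For a plain rectangle, $G_1$ begins with twists
along all connectors, so $y_{b_i}<\sum_{a\in W_i}y_a$. Hence the number of cycles
in $F_i$ is the integer part of $z_{b_i}/\sum_{a\in W_i}z_a$. The contribution of
step (1) to this number only depends on $M_0$.

For (3), note that $F$ has $j$ connector columns, and that its columns for the
letters $b_i$ of plain rectangles are unit vectors. By Lemma \ref{paths}, the
columns in each of the other $k-j$ colors are proportional up to an error
$n^Ce^{(1-\kappa)n^2}$. So $F$ is that close to a matrix of rank at most $k$, and
$\Vert\bigwedge^{k+1}F\Vert\leq n^Ce^{(k+1-\kappa)n^2}$. It follows that
$\Vert\bigwedge^{k+1}M^+\Vert\lesssim e^{(k+1-\kappa)t_n}$. Choose one normalized
column of $M^+$ of each color. By purity their exterior product is bounded below.
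So every normalized column is within $\lesssim e^{-\kappa t_n}$ of their span, which
gives (3).

Finally, the matrix of a relay has positive diagonal, and it is irreducible
because of steps (2) and (4). A product of $d$ such matrices is positive. Thus the
entries of $G_2$ lie in $[1,n^C]$, which gives (4).
\end{proof}

Define the \emph{core} $Q(M)\subset M^+\Delta$ as the set where all barycentric
coordinates are at least $\theta_n$. It contains the cores of the children of $M$.
By (1) and (2), distinct cores of level $n$ are at distance $\gtrsim e^{-2t_n}$. As
in \cite{CM20}, we study the tree by slicing with parallel planes. Let $V$ be the
span of the $j$ vectors $e_{a_l}-e_{p_1}$. It is tangent to $\Delta$.

\begin{lemma}\label{slices}
Let $\Pi$ be a translate of $V$ and let $M_0$ have level $n-1$. Then $\Pi$ meets the
cores of $\lesssim e^{jn^2}$ children of $M_0$.
\end{lemma}
\begin{proof}
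For $l\leq j$ put $f_l(x)=\Omega(M_0e_{p_l},x)/|M_0e_{p_l}|$. By (\ref{omega}), every
letter $b$ of color $l$ satisfies $\Omega(e_b,x)=x_{a_{l-1}}+x_{a_l}$, where
$x_{a_0}=0$. By purity, $f_l$ is within $C\epsilon_0$ of this functional. So for small
$\epsilon_0$ we have $|u|\leq C\max_l|f_l(u)|$ for all $u\in V$.

Let $x\in M^+\Delta$ for a child $M$, and write $x=M_0z$ and $z=FG_1y$ as above. Then
$|y|\lesssim e^{-t_n}$. Since $F$ does not change connector coordinates,
$z_a\lesssim e^{-t_n}$ for every connector $a$. Invariance of $\Omega$ gives
\[|f_l(x)|=(z_{a_{l-1}}+z_{a_l})/|M_0e_{p_l}|\lesssim e^{-t_n-t_{n-1}}.\]
Thus the cores of the children meet $\Pi$ inside a $j$-dimensional ball of radius
$\lesssim e^{-t_n-t_{n-1}}$. They are $\gtrsim e^{-2t_n}$ apart, and $t_n-t_{n-1}=n^2$.
\end{proof}

\begin{proposition}\label{lower}
For a $(j,k)$-comb, the set of $x\in\Delta$ such that the flow on $X(x)$ is minimal
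with exactly $k$ ergodic measures has Hausdorff dimension at least $d-1-j/2$.
\end{proposition}
\begin{proof}
An infinite branch $\omega=(M_n)$ of the tree defines a compact convex set
$D_\omega=\bigcap M_n\Delta=\bigcap\overline{M_n\Delta}$. By Lemma \ref{tree}(3) its
dimension is at most $k-1$. It contains limits of normalized columns of each color,
and these are $\epsilon_0$-pure. So its dimension is $k-1$, and its
$(k-1)$-dimensional volume is bounded below. By Lemma \ref{limit}, all its points
belong to the set in question.

Choose $\omega$ by picking children uniformly at random, and then choose a point
uniformly in $D_\omega$. Let $\mu$ be the law of this point. We estimate $\mu(B)$ for a
ball $B$ of small radius $r$. Choose $n$ with $e^{-2t_n}\leq r<e^{-2t_{n-1}}$, and put
$m=m_0n$ for a fixed integer $m_0$ with $\kappa m_0^3>2$. Since $t_n\sim n^3/3$, any
factor $e^{O(n^2\log n)}$ is of the form $r^{o(1)}$. By Lemma \ref{tree}(3), each
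simplex $M^+\Delta$ of level $m$ lies within distance $r$ of an affine subspace of
dimension $k-1$.

Let $B'$ be the concentric ball of radius $2r$, and let $Q_m$ be the union of the cores
of level $m$. By separation, $B'$ meets at most $e^{O(n^2)}$ cores of level $n$. By Lemma
\ref{slices}, for every translate $\Pi$ of $V$ the set $\Pi\cap B'$ meets at most
$r^{o(1)}e^{j(t_m-t_n)}$ cores of level $m$. Each of them meets $\Pi$ in a set of diameter
$\lesssim e^{-2t_m}$, because the functionals $f_l$ formed with $M^+$ in place of $M_0$ are
$\lesssim e^{-2t_m}$ on $M^+\Delta$. Fubini's theorem gives
\begin{equation}\label{fubini}
\vol(Q_m\cap B')\leq r^{d-1-j+o(1)}e^{j(t_m-t_n)}e^{-2jt_m}
=r^{d-1-j/2+o(1)}e^{-jt_m}.
\end{equation}

Suppose that $M$ has level $m$ and that $x\in M\Delta\cap B$. Let $S$ be the set of
differences of points of $M^+\Delta$, scaled by $\theta_m$. It is convex and symmetric,
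$\vol(S)\gtrsim e^{-dt_m}$, and $x+S\subset Q(M)$ by Lemma \ref{tree}(4). We can divide $S$
into $Cr^{1-k}$ sets of diameter at most $r$. If $S'$ is one of largest volume and
$s\in S'$, then $x+(S'-s)/2\subset Q(M)\cap B'$. Hence
\[\vol(Q(M)\cap B')\geq r^{k-1+o(1)}e^{-dt_m}.\]
By (\ref{fubini}), there are at most $r^{d-k-j/2+o(1)}e^{(d-j)t_m}$ such $M$. Each is chosen
with probability $\lesssim e^{-(d-j)t_m}$. Finally, $B$ occupies at most the fraction
$Cr^{k-1}$ of any $D_\omega$. Thus $\mu(B)\leq r^{d-1-j/2+o(1)}$, uniformly in $B$, and the
mass distribution principle applies.
\end{proof}

\section{Closed geodesics and the upper bound}

In this section there are no marked points. Let $\cC_{j,\epsilon}$ be the set of surfaces in
$\cC$ with $j$ disjoint saddle connections which are independent in $H_1(X,\Sigma)$ and lie
on flat geodesic representatives of simple closed curves of extremal length at most
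$\epsilon$. We use the following consequence of \cite[Definition 1.4 and Theorem 1.5]{EMR19}.
Let $d=\dim_{\mathbb C}\cC$. For every $\eta>0$ there is $\epsilon>0$ such that for all large
$R$ and all $\theta\in[0,1]$, at most
\begin{equation}\label{count}
e^{(d-j\theta+\eta)R}
\end{equation}
closed orbits of area one and length at most $R$ spend at least the fraction $\theta$ of their
time in $\cC_{j,\epsilon}$.

From now on $j=j(\cC,k)$. The first part of the next proof adapts Masur's argument
\cite{M92}.

\begin{lemma}\label{thin}
Suppose that the vertical flow of $X\in\cC$ is minimal and that its area measure has $k\geq2$
ergodic components. Let $\epsilon>0$ and $K\geq1$. Then for all large $t$, every surface in
$\cC$ which is $K$-close to $\Phi^tX$ lies in $\cC_{j,\epsilon}$.
\end{lemma}
\begin{proof}
Otherwise there are $t_n\to\infty$ and surfaces $X_n'\notin\cC_{j,\epsilon}$ which are $K$-close
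to $X_n=\Phi^{t_n}X$. We pass to subsequences freely. After a choice of markings, the Riemann
surfaces $X_n$ converge to a stable curve by pinching a multicurve $\Gamma$. The forms converge
away from the nodes to a square integrable form, which is therefore holomorphic on each
normalized component. Call a component $Y$ of the complement of $\Gamma$ \emph{large} if the
limit does not vanish on it. Large components have positive genus.

All area which escapes from compact parts of the large components lies, up to $o(1)$, in flat
cylinders with cores in $\Gamma$ (compare \cite{R07}). Indeed, in a collar $zw=\zeta_n$,
$|z|,|w|<\rho$, the form is $r_n\,dz/z+f_n(z)dz+h_n(w)dw$ with $f_n,h_n$ bounded. The last two
terms have area $O(\rho^2)$. If the first has area bounded below, then all but $o(1)$ of that
area lies in the region $|z|,|w|<|r_n|^2$, where it dominates and produces a flat cylinder.

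Thus each ergodic component has area bounded below in a compact part of a large component or in
one of these cylinders. We claim that no large component serves two ergodic components, and
that the cylinders serving distinct ones have homologically independent cores.

Choose a continuous function on $X$ whose averages over the ergodic components are distinct. Two
points on a horizontal segment of a fixed small rectangle in a large component have vertical
orbits which, in $X$, stay $O(e^{-t_n})$ apart for a time comparable to $e^{t_n}$. By the theorems
of Birkhoff and Egorov, they lie in the same ergodic component unless one of them belongs to an
exceptional set of area $o(1)$. Ergodic components are unions of vertical leaves, so one of them
fills the rectangle up to area $o(1)$. Chains of overlapping rectangles give the first claim.

Now let $(x_n,y_n)$ be the holonomy in $X$ of the core $c_n$ of a cylinder of area bounded below.
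Its length in $X_n$ tends to zero, so $x_n\to0$ and $x_ny_n\to0$. Since $X$ has no vertical
cylinder, $|y_n|\to\infty$. The horizontal width of the cylinder is comparable to $1/|y_n|$, which
is much larger than $|x_n|$. So for all points of the cylinder outside a set of area $o(1)$, the
vertical segment of length $|y_n|$ is closed up to $c_n$ by a horizontal segment of length $|x_n|$.
By the same two theorems, $\pm[c_n]/|y_n|$ converges to the asymptotic cycle of each ergodic
component served by the cylinder. These cycles are linearly independent, and the second claim
follows.

Pass to $X_n'$ by the bilipschitz map. There $\Gamma$ is still the set of all curves whose extremal
length tends to zero. Let $G$ be the union of the saddle connections on their geodesic
representatives. It is nonempty since $k\geq2$. Its edges do not cross, and their lengths tend to
zero. It suffices to show that $G$ has rank at least $j$, which is clear if $j=1$.

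Each of our cylinders contains an essential loop whose length tends to zero and whose distance from
$\Sigma$ tends to infinity. This persists in $X_n'$, so the loop is homotopic to the core of a cylinder
there, and the maximal cylinder is a component of $X_n'-G$. Each large component $Y$ contains two
curves with intersection number one at a definite distance from $\Sigma$. They lie in a component
$N_Y$ of $X_n'-G$. The curves of $\Gamma$ have disjoint simple representatives in any neighborhood of
$G$, so $N_Y$ is homotopic into $Y$. In this way we obtain $k$ distinct \emph{distinguished} components
of $X_n'-G$, some of positive genus and the others cylinders with independent cores.

Suppose that $\cC$ is hyperelliptic. The involution preserves $\Gamma$ and $G$, and it acts by $-1$ on
$H_1(X_n',\Sigma)$. It preserves every cylinder, as in Lemma \ref{realize}. It preserves each $N_Y$, since
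the image of one of the two curves in $N_Y$ must meet the other. Let $k'\geq k$ be the number of invariant
components and $e$ the number of invariant edges; these edges are reversed. Taking traces in
(\ref{exact}) gives $1-k'-e+{\rm rank}(G)=0$. So ${\rm rank}(G)\geq k-1$.

Finally suppose that all zeros are even, that $k=g$ and that $G$ has rank one. We show that the spin is
odd. Classes of saddle connections are primitive, so the edges of $G$ are homologous when suitably
oriented.

If the edges are not closed, then each component of $X_n'-G$ closes up, by gluing its two edges, to a
translation surface of the same genus. So all components have positive genus, and there are exactly $g$ of
them, each a slit flat torus. The two zeros then have order $g-1$, so $g$ is odd. Each torus contributes $1$
to the Arf invariant, and the spin is odd.

If the edges are closed, then the components are blocks of total genus $g-1$, and the cores of the cylinders
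among them are homologous. So one distinguished block is a cylinder and the other $g-1$ have genus one. All
remaining blocks have genus zero and are cylinders. Suppose that a block $N_Y$ has two boundary circles.
They are short and homotopic into $Y$. Non-peripheral curves in $Y$ have length bounded below, so both circles
belong to $\Gamma$. Their angles exceed $\pi$, since otherwise $N_Y$ would be a cylinder with core in $\Gamma$.
As $\hat N_Y$ has genus two, $N_Y$ has type $(1,1)$. A curve in $N_Y$ parallel to the boundary then has odd
turning number. It is homologous to the core of a cylinder, which is impossible when all zeros are even. Thus
every $N_Y$ has type $(2)$ and $\phi(\hat N_Y)=1$. By Lemma \ref{blocks} the spin is odd.
\end{proof}

Choose a permutation on $d=\dim_{\mathbb C}\cC$ letters whose suspensions lie in $\cC$. Fix
$\tau_0\in\Theta_*$ with $|\tau_0|=1$, and write $X_\lambda=X(\lambda,\tau_0)$. Let $Z(t_0,t)$ be the set of
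$\lambda\in\Delta_*$ such that, for all $s\in[t_0,t]$, every surface in $\cC$ which is $K$-close to
$\Phi^sX_\lambda$ lies in $\cC_{j,\epsilon}$.

\begin{lemma}\label{volume}
There is $K\geq1$ with the following property. For every $\eta>0$ there is $\epsilon>0$ such that, for each
$t_0$ and all large $t$, we have $\vol Z(t_0,t)\leq e^{-(j-\eta)t}$.
\end{lemma}
\begin{proof}
Let $\gamma$ be the $t$-prefix of $\lambda\in Z(t_0,t)$ and let $B=B_\gamma$. The matrix $B$ has a Perron
Frobenius eigenvector $\lambda_\gamma\in B\Delta_*$ with eigenvalue $e^\ell$, where
$\ell=\log\Vert B\Vert+O(1)$. The matrix $B^{-1}$ has an eigenvector $\tau_\gamma$ of norm one in the closure of
$\Theta_*$, with the same eigenvalue since area is preserved. The orbit of $X(\lambda_\gamma,\tau_\gamma)$ closes
up at time $\ell$.

We compare it with the orbit of $X_\lambda$. First move $\lambda$ linearly to $\lambda_\gamma$. At time $\ell$ this
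path has coordinates $(e^\ell B^{-1}\lambda_u,e^{-\ell}B^{-1}\tau_0)$. The first coordinate lies over $\Delta_*$ and
has norm comparable to one, the second lies in $\Theta_*$, and the area is comparable to one. So the path stays in a
fixed compact set of coordinates, and it can be divided into a bounded number of steps of norm at most $1/2$. By
(\ref{monotone}) the steps have norm at most $1/2$ at all earlier times. Next move $\tau_0$ linearly to
$\tau_\gamma$. This takes a bounded number of such steps at time zero, and hence at all later times. By Lemma
\ref{close}, the two orbits are $K$-close on $[0,\ell]$ for a uniform $K$. The closed orbit therefore spends time at
least $t-t_0-O(1)$ in $\cC_{j,\epsilon}$.

The points $X(\lambda_\gamma,\tau_\gamma)$, with $\tau_\gamma$ rescaled to give area one, lie in a compact immersed
transversal to the flow. An orbit segment of length $\ell$ meets it $O(\ell)$ times, and $\gamma$ is determined by
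$\lambda_\gamma$ and $\nu\leq2t$. So the number of prefixes with $\ell\leq R$ which give the same closed orbit is at
most polynomial in $R$ and $t$.

By (\ref{tail}) there is a constant $A$, independent of $\eta$, such that $\ell\leq At$ outside a set of volume
$e^{-jt}$. Use (\ref{count}) with $\eta/(2A)$ in place of $\eta$. The prefixes with $R-1<\ell\leq R$ contribute, up to a
factor polynomial in $t$, volume at most
\[e^{-dR}\,e^{(d+\eta/(2A))R-j(t-t_0)}.\]
Summing over the integers $R\leq At+1$ proves the lemma.
\end{proof}

In view of Lemma \ref{homogeneous}, the Theorem is equivalent to the following statement.

\begin{proposition}\label{final}
For $2\leq k\leq g$ we have $\delta(\cC,k)=j(\cC,k)/2$.
\end{proposition}
\begin{proof}
Lemma \ref{realize} and Proposition \ref{lower} give $\delta(\cC,k)\leq j/2$. For the converse it suffices to bound the
dimension of $E=E_k(\pi)\cap B_*\Delta_*$ for the permutation chosen above.

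For $\lambda\in E$ let $\lambda'$ be the class of the average of the $k$ ergodic probability measures of $T_\lambda$. The
distribution function of this measure conjugates $T_\lambda$ to $T_{\lambda'}$. So $\lambda'\in B_*\Delta_*$, and
$X_{\lambda'}$ satisfies the assumptions of Lemma \ref{thin}. Moreover, $\lambda$ is the class of an invariant measure of
$T_{\lambda'}$ which is at most $k$ times Lebesgue measure. For $t\geq0$ put
\[B_t(\lambda',\rho)=\Bigl\{\lambda'+v\ \Big|\ \sum v_\alpha=0,\
\Vert e^tv\Vert_{\Phi^tX_{\lambda'}}\leq\rho\Bigr\}.\]
By (\ref{monotone}), $\lambda\in B_t(\lambda',k)$ for all $t$. Also $B_t(\lambda',k+1)$ contains the ball of radius
$e^{-2t}/C$ about $\lambda$.

Fix $\rho\leq1/2$ so small that all $B_0(\lambda',\rho)$ lie in $\Delta_*$. Let $\eta>0$, and take $K$ and $\epsilon$ from
Lemma \ref{volume}. By Lemma \ref{close} and Lemma \ref{thin}, applied with $2K$, each $\lambda\in E$ has an integer $t_0$
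such that $B_t(\lambda',\rho)\subset Z(t_0,t)$ for all $t\geq t_0$. Let $E(t_0)$ be the set of those $\lambda$ for which
$t_0$ works.

For fixed $t$, choose a maximal disjoint family $B_t(\lambda_i',\rho)$ with $\lambda_i\in E(t_0)$. For any $\lambda\in E(t_0)$,
the set $B_t(\lambda',\rho)$ meets some $B_t(\lambda'_i,\rho)$. By Lemma \ref{close} the norms at the two centers differ by a
factor of at most $4$. Hence $B_t(\lambda',k+1)\subset B_t(\lambda_i',4k+7)$. The $e^{-2t}/C$-neighborhood of $E(t_0)$ therefore
has volume at most
\[C\sum_i\vol B_t(\lambda_i',\rho)\leq C\vol Z(t_0,t)\leq Ce^{-(j-\eta)t}\]
for large $t$. So the upper box dimension of $E(t_0)$ is at most $d-1-(j-\eta)/2$. Take the union over $t_0$ and let
$\eta\to0$.
\end{proof}

\bigskip

{\bf Remark:} 1) Unless $\cC$ is hyperelliptic or has even spin, the interval exchanges with the largest possible number $g$ of
ergodic measures have the same dimension as all minimal interval exchanges which are not uniquely ergodic. The reason is that a
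single small period can cut the surface into $g$ homologically independent pieces.

2) Our combs are oriented train tracks, and Lemma \ref{thin} uses the homology classes of the ergodic measures. The corresponding
question for non-orientable measured foliations is not treated here.

\end{document}
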